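\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\HH{\mathcal{H}}
\newcommand\EE{\mathcal{E}}
\newcommand\TT{\mathcal{T}}
\newcommand\KK{\mathcal{K}}
\newcommand\XX{\mathcal{X}}
\newcommand\eps{\varepsilon}
\newcommand\ntan{\nabla_{\mathrm{tan}}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\parindent=0pt
\title[Rigidity of compact solutions]{Rigidity of the solutions with the compactness property for the energy critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing energy-critical wave equation in dimensions $3$, $4$ and $5$, without symmetry. We prove that a solution whose trajectory is precompact modulo scaling and translations is either zero or a solitary wave. This is the rigidity conjecture of Duyckaerts, Kenig and Merle, who established it under a nondegeneracy assumption.

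The main step is a Liouville theorem: a global solution whose kinetic energy vanishes on average in both time directions is stationary. In particular, non-radial pure multi-bubbles never collide elastically, whatever the number, signs, profiles, scales and positions of the bubbles.
\end{abstract}
\maketitle

\section{Introduction}
Let $N\in\{3,4,5\}$. This paper concerns the equation
\begin{equation}\label{NLW}
\partial_t^2u=\Delta u+f(u),\qquad f(u):=|u|^{p-1}u,\qquad p:=\frac{N+2}{N-2},
\end{equation}
for real-valued functions on $\RR\times\RR^N$. Every datum in $\HH:=\dot H^1\times L^2$ generates a unique maximal solution $\vec u=(u,u_t)\in C((T_-,T_+);\HH)$ with $u\in L^p_{\rm loc}((T_-,T_+);L^{2p})$, see \cite{KM}. We call $u$ global if $(T_-,T_+)=\RR$. With $F(u):=|u|^{p+1}/(p+1)$, the energy and the momentum
\[
E:=\int\Big(\frac12u_t^2+\frac12|\nabla u|^2-F(u)\Big)dx,\qquad P:=\int u_t\nabla u\,dx
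\]
are conserved. Both the equation and the energy are preserved by the scaling
\[
u^\lambda(t,x):=\lambda^{\kappa}u(\lambda t,\lambda x),\qquad\kappa:=\frac{N-2}2 .
\]

Besides the ground state $W(x)=(1+\frac{|x|^2}{N(N-2)})^{-\kappa}$, there are many sign-changing stationary solutions \cite{Ding,dPMPP}, and they have not been classified. A \emph{solitary wave} of velocity $\ell$, where $|\ell|<1$, is a Lorentz transform of a nonzero stationary solution. Equivalently, it is a nonzero solution with $u_t+\ell\cdot\nabla u=0$. Its energy is positive.

The soliton resolution conjecture asserts that a bounded solution eventually splits into solitary waves and radiation. It holds for radial solutions \cite{DKM13,DKM23,DKMM,JL}, and along a sequence of times for general ones \cite{DJKM}. A basic related question is whether anything other than a solitary wave can remain coherent during its whole life.

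\begin{definition}
A maximal solution has the \emph{compactness property} if there are $\lambda(t)>0$ and $x(t)\in\RR^N$ such that the set of the pairs
\begin{equation}\label{orbit}
\big(\lambda(t)^{\kappa}u(t,\lambda(t)\cdot+x(t)),\ \lambda(t)^{\kappa+1}u_t(t,\lambda(t)\cdot+x(t))\big),\qquad t\in(T_-,T_+),
\end{equation}
is precompact in $\HH$.
\end{definition}

Such solutions are the minimal objects of the concentration-compactness method. Kenig and Merle \cite{KM} excluded nonzero ones below the ground state. Duyckaerts, Kenig and Merle classified them in the radial case \cite{DKM11}, and in the non-radial case under a bound on the norm \cite{DKM12}. Without any such restriction, they showed that a nonzero solution with the compactness property approaches solitary waves along sequences of times \cite{DKM15,DKM16}, and they conjectured that it is itself a solitary wave. In \cite{DKM16} they proved this when a limiting stationary solution is \emph{nondegenerate}, meaning that the kernel of its linearized operator is generated by the invariances of the elliptic equation. Nondegeneracy is known for $W$ and for some particular families \cite{MW}.

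A second question concerns pure multi-bubbles. These are solutions that approach a sum of decoupled stationary solutions while $\|u_t(t)\|_{L^2}\to0$. Non-radial examples were constructed by Jendrej and Martel \cite{JM} for $N=5$ and by Gu, Jendrej and Zhao \cite{GJZ} for $N=4$. For $N=5$, Jendrej, Zhang and Zhao \cite{JZZ} determined the asymptotics of positive bubbles with comparable scales and distinct limiting centers. One would like to know whether a non-stationary solution can be a pure multi-bubble at both ends of time, that is, whether collisions can be elastic. For radial solutions they cannot \cite{DKM13,DKM23,DKMM,JL}. Without symmetry, the inelasticity theorem of Martel and Merle \cite{MM18} deals with ground states having distinct velocities; see also \cite{MM26}.

We answer both questions by a comparison argument that resembles one in \cite{JZZ} but requires no information on the stationary solutions.

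\subsection{Main results}

\begin{theorem}\label{thm:compact}
Let $N\in\{3,4,5\}$. A solution of \eqref{NLW} with the compactness property is either zero or a solitary wave.
\end{theorem}

The proof rests on the following Liouville theorem, in which neither compactness nor boundedness is assumed.

\begin{theorem}\label{thm:liouville}
Let $N\in\{3,4,5\}$ and $|\ell|<1$. Let $u$ be a global solution of \eqref{NLW} such that, for both signs,
\begin{equation}\label{hyp}
\liminf_{T\to+\infty}\frac1T\int_0^T\big\|(u_t+\ell\cdot\nabla u)(\pm t)\big\|_{L^2}^2\,dt=0 .
\end{equation}
Then $u$ is either zero or a solitary wave of velocity $\ell$.
\end{theorem}

The case $\ell=0$ contains the following statement.

\begin{corollary}[No elastic collisions]\label{cor}
A global solution with $\|u_t(t)\|_{L^2}\to0$ as $t\to\pm\infty$ is stationary. In particular, no non-stationary solution is a pure multi-bubble both as $t\to+\infty$ and as $t\to-\infty$.
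\end{corollary}

\begin{remark}
The bubbles in Corollary \ref{cor} may have any signs and may be degenerate excited states. They may form towers, and their centers may merge or diverge. The corollary also excludes homoclinic and heteroclinic orbits between stationary solutions.
\end{remark}

\begin{remark}
Both time directions are needed in \eqref{hyp}, as the solutions of \cite{JM} show. We prove nothing for $N\geq6$, and nothing about collisions of solitary waves with different velocities.
\end{remark}

\begin{remark}[Other recent works]
Chen, Holmer and Shen \cite{CHS} give a counterexample to soliton resolution with fixed profiles for $N=3$. The preprint \cite{Conf} studies resolution in continuous time for $N=3$ and also discusses the compactness property, so there may be some overlap with Theorem \ref{thm:compact} in that dimension. We use neither work.
\end{remark}

\subsection{Strategy of the proof}
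Section \ref{sec:prel} collects preliminary estimates. Theorem \ref{thm:liouville} is proved in Sections \ref{sec:ext}--\ref{sec:tail}, and Theorem \ref{thm:compact} in Section \ref{sec:compact}. Appendix \ref{app} contains an estimate needed only for $N=4$. We describe the main steps for $\ell=0$.

\medskip
\textbf{Step 1: Comparison of two energies.} In \cite[Section 7]{JZZ}, conservation of energy bounds the kinetic energy of the bubbles from above. An almost monotone functional with a virial correction, integrated from $t=+\infty$, gives the matching lower bound. This leaves no room for the remainder.

That functional is built from modulation parameters, which are not available here. We make a similar comparison with the energy $\Phi$ in self-similar variables, whose monotonicity was used in \cite{KM,DJKM}. We place the vertex of the cone at time $-a$. Under \eqref{hyp}, the limiting value of $\Phi$ is at least the conserved energy $E$, while
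\[
\Phi(0)\leq E+\frac1a\int u_t\,(x\cdot\nabla u+\kappa u)\,dx\Big|_{t=0}+\text{tail terms}.
\]
The virial term changes sign under time reversal. It therefore disappears when the forward and backward inequalities are added, much as with the two Busemann functions in the splitting theorem \cite{CG}. We find that $\frac1a\int_{-a}^a\|u_t\|_{L^2}^2dt$ is bounded by a quantity $B(a)$ which measures the spatial tail of $\vec u(0)$.

\medskip
\textbf{Step 2: The flux near the light cone.} The weight in $\Phi$ is singular on the cone, and Step 1 needs a bound for a weighted flux over an infinite time interval. This bound follows from an estimate on the derivative of $u$ under scaling. That derivative solves the linearized equation and emits no radiation. The use of exterior radiation goes back to the channel of energy method \cite{DKM13}; see \cite{DKMM,LSWa} for earlier decay estimates on non-radiative solutions.

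\medskip
\textbf{Step 3: Decay of the tail.} We apply the scaling estimate at two different times and subtract. This shows that the tail is almost static, hence almost harmonic. For $N=4,5$ we deduce $B(a)=O(a^{-3/2})$, so that $u_t=0$. For $N=3$ we only get $B(a)=O(a^{-1})$, and a virial identity completes the proof.

\subsection{Notation}
\begin{itemize}
\item We write $\Lambda:=x\cdot\nabla+\kappa$, $\partial u:=(u_t,\nabla u)$, $\Box:=\partial_t^2-\Delta$ and $\gamma(y):=(1-|y|^2)^{-1/2}$. The gradient splits into a radial part $u_r$ and a tangential part $\ntan u$.
\item $\HH^\beta:=\dot H^\beta\times\dot H^{\beta-1}$, so that $\HH=\HH^1$. The free wave group is $S(t)$.
\item For a solution $u$ we set $\EE(t,r):=\|\partial u(t)\|_{L^2(|x|>r)}$ and
\begin{align*}
B(t,T)&:=\int\min\Big(1,\frac{|x|^2}{T^2}\Big)|\partial u(t)|^2dx=\frac2{T^2}\int_0^Tr\,\EE(t,r)^2dr,\\
b(T)&:=\frac1{T^2}\int_{|x|\leq T}\big(|x|^2|\partial u(0)|^2+u(0)^2\big)dx,\qquad K(T):=\frac1T\int_{-T}^T\|u_t\|_{L^2}^2dt .
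\end{align*}
We abbreviate $\EE(r):=\EE(0,r)$ and $B(T):=B(0,T)$. The function $B(T)$ is nonincreasing and tends to $0$.
\item Implicit constants may depend on $\|\vec u(0)\|_{\HH}$, except in Section \ref{sec:ext} and Appendix \ref{app}, where they are universal.
\end{itemize}

\section{Preliminaries}\label{sec:prel}
\subsection{Conservation laws}
Put $e:=\frac12|\partial u|^2-F(u)$ and $\mathcal L:=u_t^2-e$. In the sense of distributions,
\begin{align}
\partial_te&=\dv(u_t\nabla u),\label{en}\\
\partial_t(u_t\partial_ju)&=\dv(\partial_ju\nabla u)+\partial_j\mathcal L,\label{mom}\\
\partial_t(u_t\Lambda u)&=\dv(\Lambda u\nabla u+x\mathcal L)-u_t^2.\label{vir}
\end{align}
Since $f(u)\in L^1_{\rm loc}L^2$, these and the other multiplier identities below are justified by mollification. We shall also use the local energy inequality. It bounds $\|\partial w(t)\|_{L^2(A)}$ by the $L^2$ norm of $\partial w(t')$ on the $|t-t'|$-neighborhood of $A$, plus the $L^1L^2$ norm of $\Box w$ on the domain of dependence between the two times.

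\subsection{Estimates outside a ball}
\begin{lemma}
For $v\in\dot H^1$ and almost every $r>0$,
\begin{gather}
\frac1r\int_{|x|=r}v^2+\int_{|x|>r}\frac{v^2}{|x|^2}+\|v\|_{L^{p+1}(|x|>r)}^2\lesssim\|\nabla v\|_{L^2(|x|>r)}^2,\label{hardy}\\
\int_{|x|=r}|v|^{p+1}\lesssim\|\nabla v\|_{L^2(|x|>r)}^{p-1}\int_{|x|=r}\Big(|\ntan v|^2+\frac{v^2}{r^2}\Big).\label{sphere}
\end{gather}
\end{lemma}
\begin{proof}
By scaling, take $r=1$. Extending $v|_{|x|>1}$ to the unit ball by its Kelvin transform at most doubles the Dirichlet integral. So \eqref{hardy} follows from the trace, Hardy and Sobolev inequalities. The trace inequality also controls $\|v\|_{L^q(\mathbb S^{N-1})}$ for $q=\frac{2(N-1)}{N-2}$. Then \eqref{sphere} follows from the Gagliardo--Nirenberg inequality $\|v\|_{L^{p+1}}^{p+1}\lesssim\|v\|_{H^1}^2\|v\|_{L^q}^{p-1}$ on the sphere.
\end{proof}
Integrating \eqref{hardy} against $r\,dr$ gives
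\begin{equation}\label{bB}
\int\min\Big(1,\frac{|x|^2}{T^2}\Big)\frac{u(t)^2}{|x|^2}dx\lesssim B(t,T),\qquad b(T)\lesssim B(T)\leq b(T)+\EE(T)^2 .
\end{equation}
The same extension, the small data theory \cite{KM} and finite speed of propagation give the next lemma.

\begin{lemma}\label{lem:small}
There is $\eps_0>0$ with the following property. If $u$ is a solution on an interval $J\ni t_0$ and $\eps:=\EE(t_0,R)\leq\eps_0$, then there is a global solution $\tilde u$ which equals $u$ for $t\in J$, $|x|>R+|t-t_0|$, and satisfies
\[
\sup_t\|\vec{\tilde u}(t)\|_{\HH}+\|\tilde u\|_{L^pL^{2p}}\lesssim\eps,\qquad\|f(\tilde u)\|_{L^1L^2}\lesssim\eps^p .
\]
\end{lemma}

\subsection{Averaged energy estimates}
\begin{lemma}\label{lem:avg}
If $u$ is a solution on $[0,4T]$, then
\begin{align}
\frac1T\int_0^{2T}\|\vec u(t)\|_{\HH}^2dt&\lesssim1+\frac1T\int_0^{4T}\|u_t\|_{L^2}^2dt,\label{avg1}\\
\frac1T\int_0^{2T}B(t,T)\,dt&\lesssim B(T)+\frac1T\int_0^{4T}\|u_t\|_{L^2}^2dt.\label{avg2}
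\end{align}
\end{lemma}
\begin{proof}
Let $\psi(x)$ be bounded and Lipschitz. Put $\eta(t):=1-\frac t{4T}$, $u_0:=u(0)$, $v:=u-u_0$ and $\bar e:=|\partial u|^2+|u|^{p+1}$. Double integrals are taken over $[0,4T]\times\RR^N$. Testing \eqref{NLW} against $\eta\psi^2v$ gives
\begin{multline*}
\iint\eta\psi^2\big(|\nabla u|^2-|u|^{p+1}-u_t^2\big)\\=\iint\Big(\eta'\psi^2u_tv-2\eta\psi v\nabla\psi\cdot\nabla u+\eta\psi^2\big(\nabla u\cdot\nabla u_0-f(u)u_0\big)\Big).
\end{multline*}
Since $\eta$ is decreasing, \eqref{en} gives
\[
\iint\eta\psi^2e\leq4T\int\psi^2\bar e(0)+8T\iint\eta\,|\psi\nabla u|\,|u_t\nabla\psi| .
\]
Now $\frac1{10}\bar e\leq e-\frac25(|\nabla u|^2-|u|^{p+1}-u_t^2)$, and $v^2\leq4T\int_0^{4T}u_t^2dt$ pointwise in $x$. Young's inequality therefore yields
\[
\iint\eta\psi^2\bar e\lesssim T\int\psi^2\bar e(0)+\iint\big(\psi^2+T^2|\nabla\psi|^2\big)u_t^2 .
\]
Take $\psi=1$ for \eqref{avg1} and $\psi=\min(1,|x|/T)$ for \eqref{avg2}. In the second case $\int\psi^2|u_0|^{p+1}\lesssim B(T)$ by \eqref{hardy}.
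\end{proof}

\subsection{Radiation fields}
Functions of $(s,\omega)\in\RR\times\mathbb S^{N-1}$ are regarded as functions of $s$ with values in $L^2(\mathbb S^{N-1})$. Their Sobolev norms refer to the variable $s$. We recall the following result; see \cite{Fr} and \cite[Theorem 2.1]{DKM19}, and \cite{CL,LSWe} for the relation between the two limits.

\begin{proposition}\label{prop:rad}
There is a linear map $\TT:\HH\to L^2(\RR\times\mathbb S^{N-1})$, with $\sqrt2\,\TT$ unitary, such that the following holds. If $v$ is a free wave and $G=\TT\vec v(0)$, then in $L^2((0,\infty)\times\mathbb S^{N-1};dr\,d\omega)$,
\begin{align*}
r^{\frac{N-1}2}v_t(t,r\omega)-G(r-t,\omega)&\to0\quad\text{as }t\to+\infty,\\
r^{\frac{N-1}2}v_t(t,r\omega)-(\mathsf HG)(-r-t,-\omega)&\to0\quad\text{as }t\to-\infty .
\end{align*}
Up to a sign, $\mathsf H$ is the identity if $N$ is odd and the Hilbert transform in $s$ if $N$ is even.
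\end{proposition}

The map $\TT$ turns $S(t)$ into translation in $s$. By the spectral theorem it turns each radial multiplier $m(|D_x|)$ into $m(|D_s|)$.

Let $I$ be the Fourier multiplier with symbol $(-i\sigma)^{-1/2}$, that is, $IG(s)=\pi^{-1/2}\int_0^\infty a^{-1/2}G(s+a)\,da$. To treat the three dimensions together, we set
\[
(\KK,\nu,\beta_0):=\begin{cases}(\TT,\,0,\,1)&\text{if }N=3,5,\\(I\TT,\,\frac12,\,\frac{23}{24})&\text{if }N=4,\end{cases}\qquad\XX:=\HH\cap\HH^{\beta_0}.
\]
We call $\KK\vec v(0)$ the \emph{profile} of the free wave $v$. The map $\KK$ is an isomorphism from $\XX$ onto $\dot H^\nu\cap\dot H^{\nu+\beta_0-1}$, and
\begin{equation}\label{iso}
\|m(|D_x|)\vec v\|_{\HH}=\sqrt2\,\big\||D_s|^\nu m(|D_s|)\KK\vec v\big\|_{L^2}.
\end{equation}
If $v$ has profile $k$, then $v^\lambda$ has profile $k^\lambda(s):=\lambda^{\frac12-\nu}k(\lambda s)$.

\begin{lemma}\label{lem:cut}
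Let $\theta$ be smooth with $\theta'\in C_c^\infty(\RR)$. Let $|\alpha|<\frac12$ and $\max(\alpha,0)\leq\alpha'\leq1$. Then
\[
\|\theta\varphi\|_{\dot H^\alpha}\lesssim\|\varphi\|_{\dot H^\alpha},\qquad\|\theta\varphi\|_{\dot H^{\alpha'}}\lesssim\|\varphi\|_{\dot H^\alpha}+\|\varphi\|_{\dot H^{\alpha'}} .
\]
If $\theta$ has compact support, the last right-hand side also bounds $\|\theta\varphi\|_{H^{\alpha'}}$.
\end{lemma}
\begin{proof}
Indicators of half-lines are multipliers of $\dot H^\alpha(\RR)$ for $|\alpha|<\frac12$, and $\theta$ is a constant plus an integral of such indicators. This gives the first bound.

For the other bounds, split $\varphi=\varphi_0+\varphi_1$ into frequencies below and above $1$. The term $\theta\varphi_1$ is handled by the boundedness of $\theta$ on $H^{\alpha'}$. For $\theta\varphi_0$, use the first bound and $\|\varphi_0\|_{L^\infty}+\|\varphi_0'\|_{L^2}\lesssim\|\varphi\|_{\dot H^\alpha}$, which controls $\|(\theta\varphi_0)'\|_{L^2}$.
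\end{proof}

\begin{lemma}\label{lem:Y}
Let $v$ be a free wave with $\vec v(0)\in\XX$ and with profile $k$. Assume that $k$ has compact support, or that $N$ is odd and $sk\in L^2$. Then
\[
\sup_t\big\|(t\partial_t+\Lambda+\tfrac12+\nu)v(t)\big\|_{L^2}\lesssim\|sk\|_{\dot H^\nu}.
\]
\end{lemma}
\begin{proof}
By approximation we may assume that $k$ is smooth and compactly supported in $s$. Differentiating $v^\lambda$ at $\lambda=1$, we see that $(t\partial_t+\Lambda+\frac12+\nu)v$ is a free wave with profile $(sk)'$. Its $\HH^0$ norm is conserved, and equals $\sqrt2\|sk\|_{\dot H^\nu}$ by \eqref{iso}.
\end{proof}

\section{Control of the solution outside a light cone}\label{sec:ext}
\begin{proposition}\label{prop:ext}
Let $u$ be a global solution with $\liminf_{t\to\pm\infty}\|u_t(t)\|_{L^2}=0$. If $\eps:=\EE(1)$ is small enough, then the following hold.

{\rm(i)} In the region $|x|>1+|t|$ we have $u=v+w$, where
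\[
\sup_t\big\|(t\partial_t+\Lambda+\tfrac12+\nu)v(t)\big\|_{L^2}\lesssim\eps,\qquad\sup_t\|\vec w(t)\|_{\HH}\lesssim\eps^p .
\]

{\rm(ii)} For all $t\in\RR$ and $\rho\geq1+|t|$,
\[
\|(t\partial_t+\Lambda)u(t)\|_{L^2(\rho<|x|<\rho+1)}\lesssim\rho^{1/6}\eps .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: Vanishing of the profiles.} Let $\tilde u$ be given by Lemma \ref{lem:small} with $t_0=0$ and $R=1$. Put $\vec v_\pm:=\lim_{t\to\pm\infty}S(-t)\vec{\tilde u}(t)$. By Proposition \ref{prop:rad}, $\|\tilde u_t(t)\|_{L^2(|x|>1+|t|)}$ has limits as $t\to\pm\infty$. These limits vanish by assumption, so
\begin{equation}\label{norad}
\TT\vec v_+=0\ \text{ for }s>1,\qquad\mathsf H\TT\vec v_-=0\ \text{ for }s<-1 .
\end{equation}
We claim that
\begin{equation}\label{claim}
\|\vec{\tilde u}(0)\|_{\XX}\lesssim\eps,\qquad\|\vec v_\pm-\vec{\tilde u}(0)\|_{\XX}\lesssim\eps^p,\qquad\KK\vec v_\pm=0\ \text{ for }\pm s>1 .
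\end{equation}
For odd $N$ this is \eqref{norad} together with Lemma \ref{lem:small}. For $N=4$ it is proved in Appendix \ref{app}.

Fix a smooth partition of unity $1=\theta_-+\theta_0+\theta_+$ on $\RR$, with $\theta_\pm$ supported in $\{\pm s\geq1\}$ and $\theta_0$ supported in $[-2,2]$. Put $k:=\KK\vec{\tilde u}(0)$.

\medskip
\textbf{Step 2: Proof of (i).} Let $v$ be the free wave with profile $\theta_0k$, and let $w:=\tilde u-v$. The bound on $v$ follows from Lemmas \ref{lem:Y} and \ref{lem:cut}. By \eqref{claim},
\[
k-\theta_0k=\sum_\pm\theta_\pm\KK(\vec{\tilde u}(0)-\vec v_\pm).
\]
By Lemma \ref{lem:cut}, this function is $O(\eps^p)$ in $\dot H^\nu$. So $\|\vec w(0)\|_{\HH}\lesssim\eps^p$, and the bound on $w$ follows from $\Box w=f(\tilde u)$.

\medskip
\textbf{Step 3: The linearized flow.} For $1<\lambda\leq2$, let $h: =(\tilde u^\lambda-\tilde u)/(\lambda-1)$. Then $\Box h=Vh$, where $\|V\|_{L^{p'}L^{2p'}}\lesssim\eps^{p-1}$ and $p'=p/(p-1)$.

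Multiplication by $V$ maps $L^pL^{2p}$ to $L^1L^2$. It also maps $L^\infty L^2$ to the dual of $L^pL^{2p}$. By the Strichartz estimate and its dual, the Duhamel formula for $\Box-V$ can therefore be solved by iteration both in $L^\infty\HH^1\cap L^pL^{2p}$ and in $L^\infty\HH^0$. The iterates are the same in the two spaces. Hence
\[
S(-t)\vec h(t)=\vec h(0)+\mathcal R(t)\vec h(0),\qquad t\in[-\infty,+\infty],
\]
where the linear operator $\mathcal R(t)$ has norm $O(\eps^{p-1})$ on $\HH^0$ and on $\HH^1$. By interpolation the same bound holds on $\HH^\beta$ for $0\leq\beta\leq1$.

For $M\geq1$ put
\[
m(\xi):=\min(M\xi^{\beta_0-1},\xi^{-1/3},\xi^{-1}),\qquad\|\vec g\|_*:=\|m(|D_x|)\vec g\|_{\HH}.
\]
This norm is finite on $\XX$. Split $\vec g$ according to the three frequency ranges on which the three terms realize the minimum, and use the bounds on $\HH^{\beta_0}$, $\HH^{2/3}$ and $\HH^0$. This gives, uniformly in $M$ and $t$,
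\begin{equation}\label{Rstar}
\|\mathcal R(t)\vec g\|_*\lesssim\eps^{p-1}\|\vec g\|_* .
\end{equation}

\textbf{Step 4: Proof of (ii).} We transport $\|\cdot\|_*$ to profiles by \eqref{iso}. Uniformly in $M$, its dual norm is equivalent to
\[
\|\varphi\|_\sharp:=M^{-1}\|\varphi\|_{\dot H^{1-\beta_0-\nu}}+\|\varphi\|_{\dot H^{1/3-\nu}}+\|\varphi\|_{\dot H^{1-\nu}}.
\]
The first two exponents lie in $(-\frac12,\frac12)$. By Lemma \ref{lem:cut} and duality, multiplication by $\theta_\pm$ is bounded for $\|\cdot\|_*$, uniformly in $M$.

Let $k_h:=\KK\vec h(0)$. By \eqref{claim} and $\lambda>1$, the profile of $\vec h(0)+\mathcal R(\pm\infty)\vec h(0)$ vanishes for $\pm s>1$. Consequently
\begin{equation}\label{kh}
k_h=\theta_0k_h-\sum_\pm\theta_\pm\KK\mathcal R(\pm\infty)\vec h(0).
\end{equation}
To bound the first term, write
\[
k_h=\frac1{\lambda-1}\int_1^\lambda\Big(s\partial_s+\frac12-\nu\Big)k^\mu\,\frac{d\mu}\mu .
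\]
By \eqref{claim} and Lemma \ref{lem:cut}, $\|k^\mu\|_{H^\nu(-3,3)}\lesssim\eps$ for $1\leq\mu\leq2$. Hence
\[
|\langle\theta_0k_h,\varphi\rangle|\lesssim\eps\|\theta_0\varphi\|_{H^{1-\nu}}\lesssim\eps\|\varphi\|_\sharp .
\]
Now \eqref{kh} and \eqref{Rstar} give $\|\vec h(0)\|_*\lesssim\eps+\eps^{p-1}\|\vec h(0)\|_*$. The norm is finite because $\vec h(0)\in\XX$, so the last term can be absorbed. By \eqref{Rstar} again, $\|\vec h(t)\|_*\lesssim\eps$ for all $t$.

Letting $M\to\infty$, we obtain $h(t)=h_0+h_1$ with $\|h_0\|_{L^2}+\|h_1\|_{\dot H^{2/3}}\lesssim\eps$. The trace inequality $\int_{|x|=r}h_1^2\lesssim r^{1/3}\|h_1\|_{\dot H^{2/3}}^2$ then yields
\[
\|h(t)\|_{L^2(\rho<|x|<\rho+1)}\lesssim\rho^{1/6}\eps .
\]
Finally, $h(t)\to(t\partial_t+\Lambda)\tilde u(t)$ in distributions as $\lambda\to1$.
\end{proof}

\section{Energy expansion in self-similar variables}\label{sec:energy}
\subsection{The monotonicity formula}
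Fix a vertex $(t_*,x_*)$ and put
\[
\tau:=t-t_*,\qquad y:=\frac{x-x_*}\tau,\qquad\zeta:=u_t+y\cdot\nabla u+\frac{\kappa u}\tau .
\]
For $\tau>0$ and $|y|<1$, with $\gamma=\gamma(y)$, define
\begin{align*}
\mathfrak m&:=\gamma\Big(\frac12\zeta^2+\frac12|\nabla u|^2-\frac12(y\cdot\nabla u)^2+\frac{N(N-2)}8\frac{u^2}{\tau^2}-F(u)\Big),\\
\mathfrak j&:=y\,\mathfrak m-\gamma\zeta\big(\nabla u-y(y\cdot\nabla u)\big)-\gamma\,y\,\zeta^2 .
\end{align*}
Then
\begin{equation}\label{mono}
\partial_t\mathfrak m+\dv\mathfrak j=-\frac{\gamma^3\zeta^2}\tau .
\end{equation}
Indeed, the function $w(\sigma,y):=\tau^\kappa u$, where $\sigma=\log\tau$, satisfies
\[
w_{\sigma\sigma}-\frac1\gamma\dv\big(\gamma\nabla w-\gamma y(y\cdot\nabla w)\big)+\frac{N(N-2)}4w-f(w)=2y\cdot\nabla w_\sigma+(N-1)w_\sigma .
\]
After multiplication by $\gamma w_\sigma$, the right-hand side becomes $\dv(\gamma yw_\sigma^2)-\gamma^3w_\sigma^2$. Since $w_\sigma=\tau^{\kappa+1}\zeta$, returning to the variables $(t,x)$ gives \eqref{mono}. We also record the expansion
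\begin{equation}\label{mexp}
\gamma^{-1}\mathfrak m=e+u_t\Big(y\cdot\nabla u+\frac{\kappa u}\tau\Big)+O\Big(\frac{|u|\,|y\cdot\nabla u|}\tau+\frac{u^2}{\tau^2}\Big).
\end{equation}

\begin{lemma}\label{lem:limit}
Let $|\ell|<1$ and $t_n\to+\infty$. Assume that $\vec u(t_n)$ is bounded in $\HH$ and that
\begin{equation}\label{conc}
\|\partial u(t_n)\|_{L^2(|x-\ell t_n|>\delta t_n)}\to0\qquad\text{for every }\delta>0 .
\end{equation}
Let $\chi_n$ be functions of $|y|$ with values in $[0,1]$, supported in $|y|<1$ and equal to $1$ for $|y|\leq(1+|\ell|)/2$. Then, for any fixed vertex,
\[
\liminf_{n\to\infty}\int\chi_n\mathfrak m(t_n)\,dx\geq\gamma(\ell)(E+\ell\cdot P).
\]
\end{lemma}
\begin{proof}
We have $\gamma^{-1}\mathfrak m\geq\frac12|\ntan u|^2+\frac38u^2/\tau^2-F(u)$, where $\ntan$ refers to spheres centered at $x_*$. By \eqref{sphere} and \eqref{conc}, for large $n$ the integral of $\mathfrak m(t_n)$ over almost every such sphere with $|y|\geq(1+|\ell|)/2$ is nonnegative.

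In the remaining ball $\gamma$ is bounded, and we use \eqref{mexp}. H\"older's inequality, \eqref{hardy} and \eqref{conc} give $\|u(t_n)\|_{L^2(|x|\leq3t_n)}=o(t_n)$. So the terms containing $u/\tau$ tend to $0$. The other terms concentrate at $y=\ell$ and converge to $\gamma(\ell)(E+\ell\cdot P)$.
\end{proof}

\subsection{Control of the kinetic energy}
\begin{proposition}\label{prop:kin}
Let $u$ be a global solution satisfying \eqref{hyp} with $\ell=0$. There is $M_0\geq1$ such that, for all large $T$,
\begin{equation}\label{KB}
B(T)\lesssim b(M_0T),\qquad K(T)\lesssim B(T).
\end{equation}
\end{proposition}

\begin{proof}
In Steps 1--3 we replace $u$ by $u^T$. Thus $T=1$, and $\eps:=\EE(1)$ is as small as we wish. We take the vertex $(-4,0)$, so that $\tau=t+4$. Let $\chi=\chi(\tau-|x|)$, where $\chi$ is smooth and nondecreasing, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Set
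\[
\Phi(t):=\int\chi\,\mathfrak m\,dx,\qquad\mathcal D_+:=\int_0^\infty\!\!\int\chi\frac{\gamma^3\zeta^2}\tau\,dx\,dt .
\]

\textbf{Step 1: The end values of $\Phi$.} By \eqref{hyp} and Lemma \ref{lem:avg}, there are $t_n\to+\infty$ such that $\vec u(t_n)$ is bounded and $B(t_n,t_n)\to0$. Lemma \ref{lem:limit} gives
\begin{equation}\label{Phiinf}
\liminf_{n\to\infty}\Phi(t_n)\geq E .
\end{equation}
At $t=0$, the weight $\chi\gamma$ vanishes for $|x|\geq3$. It is at least $1$ for $|x|\leq2$, and it equals $1+O(|x|^2)$. Hence \eqref{mexp} and \eqref{hardy} give
\begin{equation}\label{Phi0}
\Phi(0)\leq E+\frac14\int\chi\gamma\,u_t\Lambda u\,dx\Big|_{t=0}-\frac12\EE(3)^2+Cb(3)+C\eps^{p+1}.
\end{equation}

\textbf{Step 2: The flux.} By \eqref{mono},
\[
\Phi'=-\int\chi\frac{\gamma^3\zeta^2}\tau+\int\chi'\mathfrak b,\qquad\mathfrak b:=(1-|y|)\mathfrak m+\gamma(1-|y|^2)\zeta u_r+\gamma|y|\zeta^2 .
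\]
The function $\chi'\geq0$ is supported in $\Sigma_t:=\{t+2\leq|x|\leq t+3\}$. There $1-|y|\sim\tau^{-1}$ and $\gamma\sim\tau^{1/2}$. Discarding the negative term $-F(u)$, we get on $\Sigma_t$
\begin{equation}\label{bbound}
\mathfrak b\leq C\big(\tau^{1/2}\zeta^2+\tau^{-3/2}u_r^2+\tau^{-5/2}u^2+\tau^{-1/2}|\ntan u|^2\big).
\end{equation}
Note that $\tau\zeta=(t\partial_t+\Lambda)u+4u_t$. Proposition \ref{prop:ext}(ii), Lemma \ref{lem:small} and \eqref{hardy} give
\[
\int_{\Sigma_t}\tau^2\zeta^2\lesssim\tau^{1/3}\eps^2,\qquad\int_{\Sigma_t}u_r^2\lesssim\eps^2,\qquad\int_{\Sigma_t}u^2\lesssim\tau\eps^2 .
\]
So the first three terms of \eqref{bbound} contribute $O(\tau^{-7/6}\eps^2)$.

For the last term, let $E_\chi:=\int(1-\chi)e\,dx$, which is $O(\eps^2)$. By \eqref{en} and \eqref{sphere},
\[
-E_\chi'=\int\chi'\Big(\frac12(u_t+u_r)^2+\frac12|\ntan u|^2-F(u)\Big)\geq\frac14\int\chi'|\ntan u|^2-\frac{C\eps^2}\tau .
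\]
We multiply by $\tau^{-1/2}$ and integrate by parts in time. Altogether, for $t'\geq L\geq1$,
\begin{equation}\label{late}
\int_L^{t'}\!\!\int\chi'\mathfrak b\,dx\,dt\leq CL^{-1/6}\eps^2,
\end{equation}
with $C$ independent of $L$.

For $0\leq t\leq L$, apply the local energy inequality on $\{t+2\leq|x|\leq L+3\}$, and write $u(t)=u(0)+\int_0^tu_t$. This gives
\begin{equation}\label{early}
\int\chi'\mathfrak b\,dx\leq C_L\int_{\Sigma_t}(|\partial u|^2+u^2)\leq C_L\big(b(2L+3)+\eps^{2p}\big).
\end{equation}

\textbf{Step 3: Adding the two time directions.} Combine \eqref{Phiinf}, \eqref{Phi0}, \eqref{late} and \eqref{early}. Then add the resulting inequality to the one for $u(-t)$, whose dissipation we call $\mathcal D_-$. The virial terms cancel. Since $\eps^2\leq\EE(3)^2+9b(3)$, we find
\[
\mathcal D_++\mathcal D_-+\eps^2\leq C_L\big(b(2L+3)+\eps^{p+1}\big)+CL^{-1/6}\eps^2 .
\]
We fix $L$ large, put $M_0:=2L+3$, and then take $\eps$ small. Undoing the scaling, we obtain for all large $T$
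\begin{equation}\label{diss}
\mathcal D_+(T)+\mathcal D_-(T)+\EE(T)^2\lesssim b(M_0T)\lesssim B(T),
\end{equation}
where $\mathcal D_\pm(T)$ denotes the dissipation of $u^T$. Together with \eqref{bB}, this proves the first inequality in \eqref{KB}.

\medskip
\textbf{Step 4: Conclusion.} Let $\Omega:=\{0\leq t\leq T,\ |x|\leq t+2T\}$. Applying \eqref{diss} at $T$ and at $2T$ gives
\[
\iint_\Omega|(t+a)u_t+\Lambda u|^2\lesssim T^3B(T)\qquad\text{for }a=4T\text{ and }a=8T .
\]
The two functions differ by $4Tu_t$, so $\iint_\Omega u_t^2\lesssim TB(T)$. By Lemma \ref{lem:small}, $\int_{|x|>t+2T}u_t^2\lesssim\EE(T)^2\leq B(T)$. Negative times are treated in the same way.
\end{proof}

\section{Order of the tail}\label{sec:tail}
Until Subsection \ref{ss:proof}, $u$ is a nonzero global solution satisfying \eqref{hyp} with $\ell=0$. In particular $B(T)>0$.

\subsection{The tail is asymptotically harmonic}
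\begin{lemma}\label{lem:static}
For every $M>4$,
\[
\sup_{|t|\leq T}\|u_t(t)\|_{L^2(4T<|x|<MT)}^2=o(B(T))\qquad\text{as }T\to\infty .
\]
\end{lemma}
\begin{proof}
Put $t_0:=0$. By \eqref{avg2} and \eqref{KB}, there is $t_1\in[T,2T]$ with $B(t_1,T)\lesssim B(T)$. For $i=0,1$ we have
\[
\sum_{j\geq1}4^{-j}\EE(t_i,2^{-j}T)^2\lesssim B(t_i,T)\lesssim B(T).
\]
Fix an integer $J$. We can then choose $\delta\in\{2^{-1},\dots,2^{-J}\}$ such that
\[
\eps:=\EE(t_0,\delta T)+\EE(t_1,\delta T)\qquad\text{satisfies}\qquad\delta^2\eps^2\lesssim B(T)/J .
\]
In particular $\eps^2\lesssim4^JB(T)$, which is small for large $T$.

Apply Proposition \ref{prop:ext}(i), translated to the time $t_i$ and rescaled to the radius $\delta T$. Using Hardy's inequality for $w$, we get for $|t|\leq T$ and $i=0,1$
\[
\big\|((t-t_i)\partial_t+\Lambda+\tfrac12+\nu)u(t)\big\|_{L^2(4T<|x|<MT)}\lesssim\delta T\eps+MT\eps^p .
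\]
The two functions on the left differ by $t_1u_t$. Hence
\[
\|u_t(t)\|_{L^2(4T<|x|<MT)}^2\lesssim B(T)/J+M^2(4^JB(T))^p .
\]
Divide by $B(T)$, let $T\to\infty$, and then let $J\to\infty$.
\end{proof}

\begin{lemma}\label{lem:blow}
Let $T_n\to\infty$, and let $\mu_n\to0$ with $\mu_n\geq B(T_n)$. Put $U_n:=\mu_n^{-1/2}u^{T_n}$. There are a subsequence and a harmonic function $H$ on $\{|x|>4\}$ such that, for every $M>5$,
\[
\sup_{|t|\leq1/4}\|\vec U_n(t)-(H,0)\|_{(H^1\times L^2)(5<|x|<M)}\to0 .
\]
Moreover $|H|+|x||\nabla H|\leq C|x|^{2-N}$ for $|x|\geq5$, with $C$ universal.
\end{lemma}
\begin{proof}
We work in $\{|t|<1,\ |x|>4\}$. By Lemma \ref{lem:small}, the norms $\|\partial U_n\|_{L^\infty L^2}$ and $\|U_n\|_{L^\infty L^{p+1}}$ are bounded there by a universal constant, and $\|\Box U_n\|_{L^1L^2}\to0$. By Lemma \ref{lem:static}, $\partial_tU_n\to0$ in $L^\infty L^2_{\rm loc}$. By Rellich's theorem, a subsequence therefore converges in $L^\infty L^2_{\rm loc}$ to a harmonic function $H(x)$ with $\|H\|_{L^{p+1}(|x|>4)}\leq C$. The pointwise bound follows from the expansion of $H$ in spherical harmonics.

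Testing the equation for $U_n-H$ against $\phi^2(U_n-H)$, where $\phi$ is a space-time cutoff, shows that $\partial(U_n-H)\to0$ in $L^2_{\rm loc}$. In particular, there are $t_n'\in[-\frac18,\frac18]$ with $\|\partial(U_n-H)(t_n')\|_{L^2(9/2<|x|<M+1)}\to0$. The local energy inequality extends the convergence to all $|t|\leq\frac14$ on the smaller annulus.
\end{proof}

\subsection{Decay of the tail}
\begin{proposition}\label{prop:decay}
We have $B(T)=O(T^{-3/2})$ if $N=4,5$, and $B(T)=O(T^{-1})$ if $N=3$.
\end{proposition}
\begin{proof}
\textbf{Step 1: Iteration.} Let $M\geq6$. By \eqref{KB}, $B(MT)\lesssim b(M_0MT)$. The ball $|x|\leq5T$ contributes $O(M^{-2}B(T))$ to the right-hand side. For the remaining annulus we use Lemma \ref{lem:blow} with $\mu_n=B(T_n)$. Thus every sequence $T_n\to\infty$ has a subsequence along which
\begin{equation}\label{ratio}
\limsup_{n\to\infty}\frac{B(MT_n)}{B(T_n)}\leq\frac{C_1}{M^2}\Big(1+\int_{5<|x|<M_0M}\big(|x|^2|\nabla H|^2+H^2\big)dx\Big).
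\end{equation}
Here $C_1$ is independent of $M$ and of the sequence.

The right-hand side is $O(M^{-2})$ for $N=5$, $O(M^{-2}\log M)$ for $N=4$, and $O(M^{-1})$ for $N=3$. For $N=4,5$ we can therefore fix $M$ such that $B(MT)\leq M^{-3/2}B(T)$ for large $T$. Since $B$ is monotone, the claim follows. For $N=3$ the same argument gives $B(T)=O(T^{-1/2})$.

\medskip
\textbf{Step 2: Improvement for $N=3$.} Let $G:=\TT\vec u(0)$. By Proposition \ref{prop:rad} and finite speed of propagation, the restriction of $G$ to $|s|>r$ depends only on the data in $|x|>r$. So \eqref{claim}, rescaled to the radius $r$, gives for large $r$
\[
\|G\|_{L^2(|s|>r)}\lesssim\EE(r)^5=O(r^{-5/4}).
\]
Hence $sG\in L^2$. With $u_0:=u(0)$, Lemma \ref{lem:Y} at $t=0$ shows that $\partial_r(ru_0)\in L^2(\RR^3)$. By the Cauchy--Schwarz inequality, $\|ru_0(r\,\cdot)\|_{L^2(\mathbb S^2)}$ is bounded for $r\geq1$. Therefore $\int_{|x|\leq r}u_0^2=O(r)$.

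Put $a(T):=TB(T)$, and suppose that $a(T_n)\to\infty$. Then $\|U_n(0)\|^2_{L^2(|x|<R)}=O(R/a(T_n))$ for each $R$, so $H=0$ in \eqref{ratio}. Fix $M\geq\max(6,2C_1)$. It follows that there is $A$ such that $a(MT)\leq a(T)$ whenever $T\geq A$ and $a(T)\geq A$. Since always $a(MT)\leq Ma(T)$, the function $a$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{thm:liouville}}\label{ss:proof}\mbox{}\par
\textbf{Case 1: $\ell=0$ and $N=4,5$.} By \eqref{KB} and Proposition \ref{prop:decay},
\[
\int_{-T}^T\|u_t\|_{L^2}^2dt\lesssim TB(T)\to0 .
\]
Thus $u_t=0$.

\medskip
\textbf{Case 2: $\ell=0$ and $N=3$.} The same inequality gives $u_t\in L^2(\RR\times\RR^3)$. Let $\eta\in C_c^\infty(-\frac14,\frac14)$ equal $1$ on $[-\frac18,\frac18]$. Let $\phi$ be smooth and radial, equal to $1$ for $|x|\leq5$ and to $0$ for $|x|\geq6$. Testing \eqref{vir} against $\eta(t/T)\phi(x/T)$ gives
\[
\iint\eta\phi\,u_t^2=\frac1T\iint\eta'\phi\,u_t\Lambda u-\frac1T\iint\eta\,\nabla\phi\cdot(\Lambda u\nabla u+x\mathcal L),
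\]
where the cutoffs and their derivatives are evaluated at $t/T$ and $x/T$.

By \eqref{bB}, \eqref{avg2} and \eqref{KB},
\[
\int_{-T}^T\int_{|x|\leq6T}|\Lambda u|^2\lesssim T^2\int_{-T}^TB(t,T)\,dt\lesssim T^3B(T)=O(T^2).
\]
So the first term on the right is $O(\|u_t\|_{L^2(|t|\geq T/8)})$, which tends to $0$.

For the second term, apply Lemma \ref{lem:blow} with $\mu_n=A/T_n$, where $A:=\sup_TTB(T)$. The contribution of $F(u)$ is $O(T_n\mu_n^3)$. So along a subsequence the term converges to a constant multiple of
\[
\int\nabla\phi\cdot\Big(\Lambda H\,\nabla H-\frac x2|\nabla H|^2\Big)dx .
\]
The vector field in parentheses is divergence free because $H$ is harmonic, and it is $O(|x|^{-3})$. Its flux through every sphere $|x|=r\geq5$ is therefore zero, and the integral vanishes. We conclude that $\iint u_t^2=0$.

\medskip
\textbf{Case 3: $\ell\neq0$.} After a rotation, $\ell=le_1$ with $0<l<1$. Define
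\[
v(t,x):=u\Big(\frac{t+lx_1}{\sqrt{1-l^2}},\frac{x_1+lt}{\sqrt{1-l^2}},x_2,\dots,x_N\Big).
\]
The Lorentz transform of a global solution is again a global solution \cite[Section 6]{DKM16}. Up to a constant factor, $v_t$ is the transform of $u_t+\ell\cdot\nabla u$.

The change of variables has Jacobian $1$ and maps $\{0\leq t\leq T,\ |x|\leq R+t\}$ into $\{-CR\leq t\leq C(T+R)\}$. For large $R$, Lemma \ref{lem:small} controls $v$ in $|x|>R+t$. Hence
\[
\frac1T\int_0^T\|v_t\|_{L^2}^2dt\lesssim\|\partial v(0)\|_{L^2(|x|>R)}^2+\frac1T\int_{-CR}^{C(T+R)}\|u_t+\ell\cdot\nabla u\|_{L^2}^2dt,
\]
with constants depending on $l$. Take the lower limit in $T$, and then let $R\to\infty$. Negative times are treated in the same way, so $v$ satisfies \eqref{hyp} with $\ell=0$. By Cases 1 and 2, $v$ is stationary. \qed

\section{Solutions with the compactness property}\label{sec:compact}
Let $u\neq0$ have the compactness property. Then $\vec u$ is bounded in $\HH$, and by the small data theory $\inf_t\|\vec u(t)\|_{\HH}>0$.

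\subsection{Behavior at one end of the lifespan}
We use sequential soliton resolution \cite[Theorem 1.1]{DJKM} in the following form. For a solution which is bounded in $\HH$ on $[0,\infty)$, there are $t_n\to\infty$ such that $\vec u(t_n)$ is the sum of a fixed free wave evaluated at $t_n$, of finitely many rescaled and translated solitary waves, and of an error tending to $0$ in $\HH$. The scales $\lambda_n^j$ and centers $c_n^j$ of the solitary waves are asymptotically orthogonal. They satisfy $\lambda_n^j/t_n\to0$ and $c_n^j/t_n\to\ell_j$, with $|\ell_j|<1$.

The arguments in the next two lemmas are of the kind used in \cite{KM,DKM12,DKM15}.

\begin{lemma}\label{lem:inf}
If $T_+=+\infty$, then $E>0$ and $\ell:=-P/E$ satisfies $|\ell|<1$. Moreover, \eqref{conc} holds for some $t_n\to\infty$, and \eqref{hyp} holds for the sign $+$, the time origin being chosen in the lifespan.
\end{lemma}
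\begin{proof}
A free wave evaluated at $t_n\to\infty$ tends weakly to $0$ after any sequence of rescalings and translations. On the other hand, a subsequence of \eqref{orbit} at the times $t_n$ has a nonzero strong limit. So the decomposition contains at least one solitary wave.

This solitary wave is the weak limit of $\vec u(t_n)$ in the frame $(\lambda_n^1,c_n^1)$. By compactness, it follows that $\lambda(t_n)\sim\lambda_n^1$, that $|x(t_n)-c_n^1|\lesssim\lambda_n^1$, and that the convergence is strong. Thus $E>0$, and \eqref{conc} holds with $\ell:=\ell_1$.

Let $\phi_n(x)=\phi(x/t_n)$, where $\phi$ is smooth, equal to $1$ for $|x|\leq2$ and to $0$ for $|x|\geq3$. By Lemma \ref{lem:small}, $\EE(t,2t_n)\to0$ uniformly for $t\in[0,t_n]$. So \eqref{en}--\eqref{vir} give, uniformly on this interval,
\begin{align*}
\frac d{dt}\int\phi_n\,x\,e&=-P+o(1),\\
\frac d{dt}\int\phi_n\,u_t\Lambda u&=-\|u_t\|_{L^2}^2+o(1),\\
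\frac d{dt}\int\phi_n(\ell\cdot x)\,u_t\,\ell\cdot\nabla u&=-\|\ell\cdot\nabla u\|_{L^2}^2-|\ell|^2\big(\|u_t\|_{L^2}^2-E\big)+o(1).
\end{align*}
By \eqref{conc}, the averages of the left-hand sides over $[0,t_n]$ tend to $\ell E$, $\ell\cdot P$ and $|\ell|^2\ell\cdot P$ respectively. Hence $P=-\ell E$, and the averages of $\|u_t\|_{L^2}^2$ and of $\|\ell\cdot\nabla u\|_{L^2}^2$ both tend to $|\ell|^2E$. The average of $\|u_t+\ell\cdot\nabla u\|_{L^2}^2$ therefore tends to $2|\ell|^2E+2\ell\cdot P=0$.
\end{proof}

\begin{lemma}\label{lem:fin}
If $T_+<\infty$, there is $x_+\in\RR^N$ such that $\vec u(t)$ is supported in $\{|x-x_+|\leq T_+-t\}$ for every $t\in(T_-,T_+)$.
\end{lemma}
\begin{proof}
The data \eqref{orbit} have a common time of existence, so $\lambda(t)\lesssim T_+-t$. By Lemma \ref{lem:small}, the norm of $\partial u(t)$ outside a large fixed ball stays small as $t\to T_+$, so $x(t)$ stays bounded.

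Choose $t_n\to T_+$ with $x(t_n)\to x_+$. By compactness, $\|\partial u(t_n)\|_{L^2(|x-x_+|>\delta)}\to0$ for every $\delta>0$. Apply Lemma \ref{lem:small} at the time $t_n$, with center $x_+$ and radius $\delta$. Then let $n\to\infty$ and $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:compact}}
Suppose first that $u$ is global. Lemma \ref{lem:inf}, applied to $u(t)$ and to $u(-t)$, gives \eqref{hyp} for both signs with the same $\ell=-P/E$. By Theorem \ref{thm:liouville}, $u$ is a solitary wave.

Suppose now that $u$ is not global. By time reversal, translation and Lemma \ref{lem:fin}, we may assume that $T_-=0$ and that $\vec u(t)$ is supported in $|x|\leq t$. If $T_+=\infty$, let $\ell$ be given by Lemma \ref{lem:inf}. If $T_+<\infty$, put $\ell:=x_+/T_+$. In this case too $|\ell|<1$, since otherwise the two cones containing the support of $u$ would intersect in a null set.

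For $a>0$, take the vertex $(-a,-a\ell)$ in \eqref{mono}. The support of $u$ lies strictly inside the corresponding cone. So $\Phi(t):=\int\mathfrak m\,dx$ requires no cutoff, and
\[
\Phi'=-\int\frac{\gamma^3\zeta^2}\tau\,dx .
\]
As $t\to0$, we have $y\to\ell$ uniformly on the support of $u$, and $\|u(t)\|_{L^2}\lesssim t$. By \eqref{mexp},
\[
\Phi(t)\to\gamma(\ell)(E+\ell\cdot P)\qquad\text{as }t\to0 .
\]
If $T_+<\infty$, the same argument gives the same limit as $t\to T_+$. If $T_+=\infty$, Lemma \ref{lem:limit} gives $\liminf_n\Phi(t_n)\geq\gamma(\ell)(E+\ell\cdot P)$. In both cases $\zeta\equiv0$, that is,
\[
tu_t+\Lambda u+a(u_t+\ell\cdot\nabla u)=0\qquad\text{for every }a>0 .
\]
Hence $u_t+\ell\cdot\nabla u=0$, and $u(t)$ is a translate of a fixed function. Its support shrinks to a point as $t\to0$, so $u=0$. This contradiction completes the proof. \qed

\appendix
\section{Low frequencies in dimension four}\label{app}
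We prove \eqref{claim} for $N=4$, where $f(u)=u^3$. Let $\Delta_j$, $j\in\mathbb Z$, denote the Littlewood--Paley projections, in $x$ or in $s$. Put
\[
a_j:=\|\Delta_j\vec{\tilde u}(0)\|_{\HH},\qquad d_j:=\|\Delta_j(\tilde u^3)\|_{L^1L^2},\qquad\alpha_j:=a_j+d_j .
\]
By Minkowski's inequality, $\sum_j\alpha_j^2\lesssim\eps^2$. For $M\geq1$ set
\[
w_j:=\min\big(M,\max(1,2^{-j/12})\big),\qquad A:=\sup_jw_j\alpha_j<\infty .
\]

\textbf{Step 1: A trilinear estimate.} The Strichartz estimates give
\[
\|\Delta_j\tilde u\|_{L^3L^q}\lesssim2^{j(\frac23-\frac4q)}\alpha_j,\qquad q=4,6,8 .
\]
For $j_1\leq j_2\leq j_3$, we use $q=8,6,4$ respectively, and then Bernstein's inequality from $L^{24/13}$ to $L^2$. This gives
\[
\|\Delta_i(\Delta_{j_1}\tilde u\,\Delta_{j_2}\tilde u\,\Delta_{j_3}\tilde u)\|_{L^1L^2}\lesssim2^{\frac{i-j_3}6}2^{\frac{j_1-j_3}6}\alpha_{j_1}\alpha_{j_2}\alpha_{j_3}.
\]
The left-hand side vanishes unless $i\leq j_3+4$, and in that range $w_i\lesssim2^{(j_3-i)/12}w_{j_3}$. Summing over $i$ and $j_3$, we get, uniformly in $M$,
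\begin{equation}\label{tri}
\sum_iw_id_i\lesssim A\sum_{j_1\leq j_2}2^{\frac{j_1-j_2}6}\alpha_{j_1}\alpha_{j_2}\lesssim\eps^2A .
\end{equation}
The case $M=1$ gives $\sum_id_i\lesssim\eps^3$.

\medskip
\textbf{Step 2: A representation of the profile.} Let $\rho_{\pm,i}:=I\TT\Delta_i(\vec v_\pm-\vec{\tilde u}(0))$. By Duhamel's formula and Bernstein's inequality,
\begin{equation}\label{rho}
\|\rho_{\pm,i}\|_{L^\infty}+2^{i/2}\|\rho_{\pm,i}\|_{L^2}\lesssim d_i .
\end{equation}
So $\rho_\pm:=\sum_i\rho_{\pm,i}$ is continuous, tends to $0$ as $|s|\to\infty$, and is $O(\eps^3)$.

For $G\in L^2$, the distribution $\partial_sIG\in\dot H^{-1/2}$ is well defined. The symbols of $I$ and of its adjoint $I^*$ differ by the factor $i\,\mathrm{sgn}\,\sigma$, so $\partial_sIG=\pm\partial_sI^*\mathsf HG$. Moreover, $I$ integrates over larger values of $s$, and $I^*$ over smaller ones. Therefore \eqref{norad} implies
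\begin{equation}\label{supp}
\partial_sI\TT\vec v_\pm=0\qquad\text{for }\pm s>1 .
\end{equation}
Let $k$ be a primitive of $\partial_sI\TT\vec{\tilde u}(0)$. It satisfies
\begin{equation}\label{gag}
\iint\frac{\|k(s)-k(s')\|_{L^2(\mathbb S^3)}^2}{|s-s'|^2}\,ds\,ds'\lesssim\eps^2 .
\end{equation}
By \eqref{supp}, $k+\rho_\pm$ equals a constant $c_\pm\in L^2(\mathbb S^3)$ for $\pm s>1$. If $c_+\neq c_-$, the integral \eqref{gag} over $\{s>1,\ s'<-1\}$ would diverge. So $c_+=c_-$, and we choose the primitive for which $c_\pm=0$. Then
\begin{equation}\label{krep}
k=\theta_0k-\theta_+\rho_+-\theta_-\rho_- .
\end{equation}
Since $k=O(\eps^3)$ on $(1,2)$, \eqref{gag} also gives $\|\theta_0k\|_{L^2}\lesssim\eps$.

\medskip
\textbf{Step 3: Conclusion.} For $i\geq j$, \eqref{rho} gives
\[
2^{j/2}\|\Delta_j(\theta_\pm\rho_{\pm,i})\|_{L^2}\lesssim2^{(j-i)/2}d_i .
\]
For $i<j$, we differentiate the product and use Bernstein's inequality:
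\[
2^{j/2}\|\Delta_j(\theta_\pm\rho_{\pm,i})\|_{L^2}\lesssim\|\theta_\pm'\rho_{\pm,i}\|_{L^1}+2^{-j/2}\|\partial_s\rho_{\pm,i}\|_{L^2}\lesssim d_i .
\]
Since $a_j\sim2^{j/2}\|\Delta_jk\|_{L^2}$, \eqref{krep} yields
\[
a_j\lesssim2^{j/2}\eps+\sum_i\min\big(1,2^{(j-i)/2}\big)d_i .
\]
We use this bound for $j\leq0$, and the bound $a_j\lesssim\eps$ for $j>0$. Since $w_j\min(1,2^{(j-i)/2})\leq w_i$, \eqref{tri} gives $A\lesssim\eps+\eps^2A$. Thus $A\lesssim\eps$, uniformly in $M$. Letting $M\to\infty$, we obtain
\[
\sup_j\max(1,2^{-j/12})\,a_j\lesssim\eps,\qquad\sum_j\max(1,2^{-j/12})\,d_j\lesssim\eps^3 .
\]
These two bounds imply the first two statements of \eqref{claim}. Finally, $\KK\vec v_\pm\in\dot H^{11/24}\subset L^{24}$ is constant for $\pm s>1$ by \eqref{supp}, so it vanishes there. \qed

\begin{thebibliography}{99}
\bibitem{CG} J. Cheeger, D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).
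\bibitem{CHS} X. Chen, J. Holmer, S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.
\bibitem{Conf} \emph{Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences}, preprint, arXiv:2612.11685.
\bibitem{CL} R. C\^ote, C. Laurent, \emph{Concentration close to the cone for linear waves}, Rev. Mat. Iberoam. 40 (2024).
\bibitem{dPMPP} M. del Pino, M. Musso, F. Pacard, A. Pistoia, \emph{Large energy entire solutions for the Yamabe equation}, J. Differential Equations 251 (2011).
\bibitem{Ding} W. Ding, \emph{On a conformally invariant elliptic equation on $\RR^n$}, Comm. Math. Phys. 107 (1986).
\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig, F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017).
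\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel, F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022).
\bibitem{DKM11} T. Duyckaerts, C. Kenig, F. Merle, \emph{Universality of blow-up profile for small radial type II blow-up solutions of the energy-critical wave equation}, J. Eur. Math. Soc. 13 (2011).
\bibitem{DKM12} \bysame, \emph{Universality of the blow-up profile for small type II blow-up solutions of the energy-critical wave equation: the nonradial case}, J. Eur. Math. Soc. 14 (2012).
\bibitem{DKM13} \bysame, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).
\bibitem{DKM15} \bysame, \emph{Profiles for bounded solutions of dispersive equations, with applications to energy-critical wave and Schr\"odinger equations}, Commun. Pure Appl. Anal. 14 (2015).
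\bibitem{DKM16} \bysame, \emph{Solutions of the focusing nonradial critical wave equation with the compactness property}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 15 (2016).
\bibitem{DKM19} \bysame, \emph{Scattering profile for global solutions of the energy-critical wave equation}, J. Eur. Math. Soc. 21 (2019).
\bibitem{DKM23} \bysame, \emph{Soliton resolution for the radial critical wave equation in all odd space dimensions}, Acta Math. 230 (2023).
\bibitem{Fr} F. G. Friedlander, \emph{Radiation fields and hyperbolic scattering theory}, Math. Proc. Cambridge Philos. Soc. 88 (1980).
\bibitem{GJZ} J. Gu, J. Jendrej, L. Zhao, \emph{Construction of multi-bubble solutions for the energy-critical wave equation in dimension four}, arXiv:2606.04449.
\bibitem{JL} J. Jendrej, A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023).
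\bibitem{JM} J. Jendrej, Y. Martel, \emph{Construction of multi-bubble solutions for the energy-critical wave equation in dimension 5}, J. Math. Pures Appl. 139 (2020).
\bibitem{JZZ} J. Jendrej, C. Zhang, L. Zhao, \emph{Rigidity of the multi-bubble solutions to the energy critical wave equation in dimension five}, arXiv:2605.27994.
\bibitem{KM} C. Kenig, F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation}, Acta Math. 201 (2008).
\bibitem{LSWa} L. Li, R. Shen, C. Wang, \emph{An inequality regarding non-radiative linear waves via a geometric method}, preprint (2022).
\bibitem{LSWe} L. Li, R. Shen, L. Wei, \emph{Explicit formula of radiation fields of free waves with applications on channel of energy}, Anal. PDE 17 (2024).
\bibitem{MM18} Y. Martel, F. Merle, \emph{Inelasticity of soliton collisions for the 5D energy critical wave equation}, Invent. Math. 214 (2018).
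\bibitem{MM26} \bysame, \emph{Classification of multi-solitons in one sense of time for the 5D energy-critical wave equation}, arXiv:2609.09967.
\bibitem{MW} M. Musso, J. Wei, \emph{Nondegeneracy of nodal solutions to the critical Yamabe problem}, Comm. Math. Phys. 340 (2015).
\end{thebibliography}
\end{document}
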